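\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\prob}{\mathbb{P}}
\newcommand{\pe}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\road}{\mathcal{R}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\gap}{gap}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defin}{Definition}
\newtheorem{ass}{Assumption}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\title{Polynomial lower bounds for fluctuations in planar first-passage percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Assign i.i.d.\ nonnegative weights to the edges of $\Z^2$, and let $T(0,x)$ be the passage time from $0$ to $x$. Its fluctuations are predicted to have order $\|x\|^{1/3}$, while the quantitative lower bounds known in every direction have order $\sqrt{\log\|x\|}$. We prove a polynomial bound: for an absolute constant $\chi_0>0$ and all large $x$, no interval of length $\|x\|^{\chi_0}$ contains $T(0,x)$ with probability greater than $\|x\|^{-\chi_0}$. We assume only the usual percolation condition on the atom at the bottom of the support. No moment, continuity or curvature hypothesis is needed. The main step is to show that the limit shape is uniformly convex, with a modulus of power type.
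\end{abstract}

\section{Introduction}

\subsection{Background}

Let $(t_e)$ be i.i.d.\ nonnegative weights, with distribution function $F$, on the nearest-neighbor edges of $\Z^2$. The passage time $T(\Gamma)$ of a path is the sum of its weights, and
\[
T(x,y)=\inf_{\Gamma:x\to y}T(\Gamma).
\]
A minimizing path is a geodesic. If $F(0)$ is below the bond percolation threshold $p_c=1/2$, then geodesics exist, and there is a norm $g$ such that $T(0,nx)/n\to g(x)$ in probability. The unit ball of $g$ is the limit shape. We refer to \cite{ADH} for these facts, and write $\|\cdot\|$ for the Euclidean norm.

The variance of $T(0,x)$ is predicted to have order $\|x\|^{2/3}$. Under moment conditions it is at most $C\|x\|/\log\|x\|$ \cite{BKS,DHS}. The lower bound $c\log\|x\|$ is due to Pemantle--Peres \cite{PP} for exponential weights and to Newman--Piza \cite{NP} in general. Chatterjee \cite{C} obtained fluctuations of order $\sqrt{\log\|x\|}$, with probability bounded away from zero, for a class of smooth distributions. Damron--Hanson--Houdr\'e--Xu \cite{DHHX} and Bates--Chatterjee \cite{BC} extended this to general distributions, the former with no moment condition. For absolutely continuous weights, Elboim \cite{E} proved that an interval of length one has probability at most $C/\sqrt{\log\|x\|}$.

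Polynomial lower bounds have depended on the geometry of the limit shape. Newman and Piza obtained the exponent $1/8$ in directions of positive curvature; see also \cite[Remark~3]{DHHX}. Such directions exist, but no prescribed direction is known to be one of them. A recent preprint of OpenAI \cite{OAI} proves strict convexity of the limit shape for exponential weights, and subsequent improvements are reported in \cite[Sec.~1.4]{JRS}. Strict convexity keeps geodesics within $o(\|x\|)$ of a straight line. It carries no rate, so it does not give a power of $\|x\|$.

In this paper we prove a quantitative form of strict convexity for general distributions, and deduce polynomial fluctuations in every direction.

\subsection{Main results}

Let $I$ be the infimum of the support of $F$, and $\vec p_c$ the threshold for oriented bond percolation. Our only hypothesis is that of \cite{DHHX}:
\begin{equation}\label{eq:perc}
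F(0)<p_c,\qquad\text{and}\qquad F(I)<\vec p_c\ \text{ if } I>0 .
\end{equation}

\begin{thm}\label{thm:main}
There is an absolute constant $\chi_0>0$ such that, if $F$ satisfies \eqref{eq:perc}, then for all $x\in\Z^2$ of sufficiently large norm,
\[
\sup_{a\in\mathbb R}\prob\big(T(0,x)\in[a,a+\|x\|^{\chi_0}]\big)\le\|x\|^{-\chi_0}.
\]
\end{thm}

Let $A_x$ be a median of $T(0,x)$ and $B_x=A_x+\|x\|^{\chi_0}$. Then each of the events $\{T(0,x)\le A_x\}$ and $\{T(0,x)\ge B_x\}$ has probability at least $1/2-o(1)$. This is \cite[Theorem~1]{DHHX} with $\|x\|^{\chi_0}$ in place of $\sqrt{\log\|x\|}$. It also follows that $\operatorname{Var}T(0,x)\ge\|x\|^{2\chi_0}/5$ for large $x$.

The second result is the geometric input.

\begin{thm}\label{thm:convex}
There is an absolute constant $q\in[2,\infty)$ with the following property. If $F$ satisfies \eqref{eq:perc}, then for some $c=c(F)>0$,
\[
g\Big(\frac{x+x'}2\Big)\le1-c\|x-x'\|^q\qquad\text{whenever } g(x)=g(x')=1 .
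\]
\end{thm}

Along the way we show that geodesics stay within $C\|x\|^{1-1/(4q)}$ of a straight line, in every direction (Proposition~\ref{prop:tube}).

\begin{rem}
Neither part of \eqref{eq:perc} can be dropped. If $F(0)>p_c$, then $T(0,x)$ is tight. If $I>0$ and $F(I)>\vec p_c$, then the limit shape has flat segments, and fluctuations inside the corresponding cones are bounded. See \cite[Remark~1]{DHHX}.
\end{rem}

\begin{rem}
We do not reach the predicted fluctuation exponent $1/3$, or the predicted value $q=2$. The proof gives a very large $q$, which we have not computed, and any $\chi_0<1/(16q)$.
\end{rem}

\begin{rem}
The closest precedent for Theorem~\ref{thm:convex} is \cite{OAI}. That proof assumes an exactly flat face, measures the nonnegative defect of local ``roads'' against a cocycle of Damron--Hanson \cite{DH}, and contradicts a lower bound on the defect by a contraction across scales. Our argument has the same general form, and we borrow the words road and defect. A rate requires us to treat faces that are only nearly flat, where some scales give no contraction. We do this with local flows in place of the cocycle, a count of the exceptional scales, and a surgery which passes information across them. The route from Theorem~\ref{thm:convex} to Theorem~\ref{thm:main} is that of \cite{NP} and \cite[Remark~3]{DHHX}, with a coupling in the style of \cite{C,BC}.
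\end{rem}

In Section~\ref{sec:main} we deduce Theorem~\ref{thm:main} from Theorem~\ref{thm:convex}. The latter is proved in Section~\ref{sec:convex}, which uses only Step~1 of Section~\ref{sec:main}.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

In this section the constants $c,C$ may depend on $F$.

\subsection{Step 1. Estimates under no moment condition.}

Since $F$ is nondegenerate, we can fix $I<d_0<d_1$ with $F(d_1)<1$. Following \cite{DHHX}, call an edge \emph{hi-mode} if $t_e>d_1$. Let $g^+$ be the norm associated with the weights $t_e+\one_{\{t_e>d_1\}}$. Marchand's strict inequality \cite[Theorem~1.5]{Mar}, in the form used in \cite[Sec.~2.2]{DHHX}, states that under \eqref{eq:perc} there is $\eta>0$ with
\begin{equation}\label{eq:hi}
g^+(x)\ge g(x)+\eta\|x\|\qquad\text{for all }x .
\end{equation}

We will often use Martin's bound for greedy lattice animals \cite{Mt}. It is proved there for i.i.d.\ variables, and the following version is obtained by splitting $\Z^2$ into residue classes.

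\begin{lem}\label{lem:animal}
Let $(\zeta_x)_{x\in\Z^2}$ be nonnegative and identically distributed. Suppose that variables at mutual distances greater than $R$ are independent. Then a.s.
\[
\limsup_{m\to\infty}\frac1m\max_U\sum_{x\in U}\zeta_x\le C_R\int_0^\infty\prob(\zeta_0>t)^{1/2}\,dt ,
\]
where $U$ ranges over connected sets of at most $m$ sites containing $0$, and $C_R$ depends only on $R$. For $p>2$ the integral is at most $\frac p{p-2}\|\zeta_0\|_p$.
\end{lem}

Next we use the regularization of Cerf--Th\'eret \cite{CT}. Fix $M_0$ with $F(M_0)>0.99$, and call an edge open if $t_e\le M_0$. Let $\tilde x$ be the vertex of the infinite open cluster closest to $x$, with ties broken in a translation-covariant way, and put $\mu(x)=\pe T(\tilde0,\tilde x)$. This function is finite and subadditive, and $\mu(nx)/n\to g(x)$ by \cite[Theorems~1 and~4]{CT}. Thus $g(x)\le\mu(x)\le C\|x\|$.

The \emph{$\rho$-skeleton} $z_0,\dots,z_m$ of a path starts at its first vertex, and $z_{i+1}$ is the first vertex after $z_i$ with $g(z_{i+1}-z_i)\ge\rho$, as long as there is one.

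\begin{lem}\label{lem:conc}
Suppose that $F(0)<p_c$, and let $\rho$ be large.
\begin{enumerate}
\item[(a)] With probability at least $1-e^{-\rho^c}$, all vertices $x,y$ of norm at most $\rho$ satisfy
\[
T(x,y)\ge\mu(y-x)-\rho^{2/3},\qquad T(\tilde x,\tilde y)\le\mu(y-x)+\rho^{2/3}.
\]
\item[(b)] With probability tending to one as $n\to\infty$, every self-avoiding path $\Gamma$ starting within distance $n$ of $0$, with $\rho$-skeleton $z_0,\dots,z_m$, satisfies
\[
T(\Gamma)\ge\sum_{i<m}\mu(z_{i+1}-z_i)-C\rho^{2/3}(m+n/\rho).
\]
\item[(c)] $\mu(x)\le g(x)+C\|x\|^{3/4}$ for all $x\in\Z^2$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) By Peierls' argument, with probability at least $1-Ce^{-cm}$ a given edge is surrounded by an open circuit of diameter at most $m$ in the infinite cluster. Two vertices of that cluster on or inside the circuit are joined by an open path of passage time at most $Cm^2$. In particular $\|T(\tilde0,\tilde x)\|_2\le C\|x\|$.

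Let $M=\rho^{1/20}$, and let $T_M$ be the passage time for the weights $t_e\wedge M$. Outside an event of probability $e^{-\rho^c}$, two things hold. First, each edge within distance $\rho^2$ of $0$ has such a circuit with $m=\rho^{1/100}$. Second, by \cite[Prop.~5.8]{K}, each self-avoiding path of $n\ge\rho$ edges starting within $2\rho$ of $0$ has $T_1$-time at least $cn$. Then $T_M$-geodesics between points of norm at most $2\rho$ have at most $CM\rho$ edges. One joining $\tilde x$ to $\tilde y$ has no edge of weight at least $M$, since the circuit around that edge would give a cheaper route. Hence
\[
T(\tilde x,\tilde y)=T'+O(Mm),\qquad T(x,y)\ge T',
\]
where $T'$ is the least $T_M$-time of a self-avoiding path from $x$ to $y$ with at most $CM\rho$ edges. By Talagrand's inequality for extrema of linear forms \cite[Sec.~8.1]{T}, $T'$ deviates from its median by more than $t$ with probability at most $4\exp(-ct^2/(M^3\rho))$. Together with the $L^2$ bound, this shows that the median is $\mu(y-x)+O(\rho^{0.6})$. A union bound gives (a).

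(b) Tile the plane by squares of side $\lceil\rho\rceil$. Call a square bad if some path which starts in it and has diameter at most $C\rho$ has passage time below $\mu(\text{its displacement})-C'\rho^{2/3}$. The skeleton lies in a connected set of $C(m+n/\rho)$ squares containing $0$. By (a) and Lemma~\ref{lem:animal}, for a suitable $C'$ at most $\rho^{-3}(m+n/\rho)$ of these are bad. Each contains at most $C\rho^2$ skeleton points, and each step has $\mu\le C\rho$. This proves (b).

(c) This is a simple form of Alexander's argument \cite{A}. Apply (b) to a geodesic from $0$ to $Nx$, divide by $N$, and let $N\to\infty$ along a subsequence. We obtain numbers $\lambda_v\ge0$, indexed by lattice vectors with $\|v\|\le C\rho$, such that
\[
\sum\lambda_vv=x,\qquad \sum\lambda_v\mu(v)\le g(x)+C\|x\|\rho^{-1/3}.
\]
The minimum of the second sum subject to the first equation is attained with at most two nonzero $\lambda_v$. Rounding them down and using subadditivity gives $\mu(x)\le g(x)+C\|x\|\rho^{-1/3}+C\rho$. Take $\rho=\|x\|^{3/4}$.
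\end{proof}

\subsection{Step 2. Confinement of geodesics.}

\begin{prop}\label{prop:tube}
Assume \eqref{eq:perc}. For large $x$, with probability at least $1-e^{-\|x\|^c}$, every geodesic from $0$ to $x$ stays within $C\|x\|^{1-1/(4q)}$ of the segment $[0,x]$ and has at least $\eta\|x\|/2$ hi-mode edges.
\end{prop}

\begin{proof}
Use Lemma~\ref{lem:conc} and the circuits in its proof, with $\rho$ a large multiple of $\|x\|$. Let $\Gamma$ be the portion of a geodesic from its first visit to the circuit around $0$ to its last visit to the circuit around $x$. The rest of the geodesic is inside the circuits. The endpoints of $\Gamma$ are in the infinite cluster, so $T(\Gamma)\le g(x)+C\|x\|^{3/4}$. The lower bound in Lemma~\ref{lem:conc}(a) for the weights $t_e+\one_{\{t_e>d_1\}}$, with \eqref{eq:hi}, gives the count of hi-mode edges. The same bound for $(t_e)$ shows that $\Gamma$ stays in the ball of radius $\rho$, and that its vertices $z$ satisfy
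\[
g(z)+g(x-z)-g(x)\le C\|x\|^{3/4}.
\]
Write $z=\alpha b$ and $x-z=\alpha'b'$ with $g(b)=g(b')=1$, and suppose by symmetry that $0\le\alpha\le\alpha'$. The distance $d$ from $z$ to $[0,x]$ is at most $\|z-\frac{\alpha}{\alpha+\alpha'}x\|\le\alpha\|b-b'\|$. Since $x=\alpha(b+b')+(\alpha'-\alpha)b'$, Theorem~\ref{thm:convex} bounds the left side of the display below by $c\alpha\|b-b'\|^q\ge c\,d^q\|x\|^{1-q}$. The claim follows.
\end{proof}

\subsection{Step 3. Lowering hi-mode weights.}

Put $\kappa=1/(16q)$ and $\epsilon=\|x\|^{\kappa-1}$. The region in Proposition~\ref{prop:tube} has at most $C\|x\|^{2-4\kappa}$ edges. Mark each of them independently with probability $\epsilon$. Replace the weight of every marked hi-mode edge by an independent sample of $t_e$ conditioned on $t_e\le d_0$, and let $T'$ be the new passage time.

The new law of each weight in the region has density $1+O(\epsilon)$ with respect to the old one. The joint density therefore has second moment at most $\exp(C\epsilon^2\|x\|^{2-4\kappa})$, and the total variation distance between the two environments is at most $C\|x\|^{-\kappa}$.

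On the other hand, by Proposition~\ref{prop:tube} and a binomial estimate, with probability at least $1-e^{-\|x\|^c}$ we lower at least $c\|x\|^\kappa$ weights on a geodesic, each by at least $d_1-d_0$. If $\chi_0<\kappa$ and $x$ is large, then for every $a$,
\[
\prob\big(T(0,x)\le a+\|x\|^{\chi_0}\big)\le\prob\big(T'(0,x)<a\big)+e^{-\|x\|^c}\le\prob\big(T(0,x)<a\big)+C\|x\|^{-\kappa}.
\]
This proves Theorem~\ref{thm:main}.\qed

\section{Proof of Theorem~\ref{thm:convex}}\label{sec:convex}

Let $B$ be a large absolute integer, to be fixed in Step~6, and put $q=3B$. It suffices to prove the inequality, with $c=1$, when $\|x-x'\|$ is small. The unit circle of $g$ then contains no segment, and compactness handles the other pairs. We will therefore derive a contradiction from the following.

\begin{ass}\label{ass}
There are pairs $x\ne x'$, with $g(x)=g(x')=1$ and $\|x-x'\|$ arbitrarily small, such that $g(\frac{x+x'}2)>1-\|x-x'\|^q$.
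\end{ass}

Fix such a pair. Let $\theta=2^{-a}$ be the largest power of two not exceeding $\|x-x'\|^2$, and let $\Delta=\theta^B$. From now on $c,C$ are absolute constants, independent of $B$, and other dependence is shown by subscripts. We take $\theta$ as small as needed in terms of $F$ and all absolute parameters.

The cone spanned by $x,x'$ has angle at least $c_F\theta^{1/2}$. By convexity, $g$ is linear on it up to a relative error $2\|x-x'\|^q$. After applying a lattice symmetry, we can choose $u=(1,u_2)$ in the cone, at distance at least $2\theta$ from its boundary, with $u_2\in(0,1)\cap\theta^2\Z$. Let $\ell\le g$ be linear with $\ell(u)=g(u)$. The symmetries of $g$ give $0\le\ell(e_2)\le\ell(e_1)$, so there is $v=(v_1,1)$ with $v_1\in[-1,0]\cap\theta^2\Z$ and $|\ell(v)|\le C_F\theta^2$. Writing points as $z=s(z)u+y(z)v$, we have
\begin{equation}\label{eq:flat}
g(u+\theta v)+g(u-\theta v)\le2g(u)+2\Delta,\qquad g(u)|s(z)|\le(1+C_F\theta^2)g(z).
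\end{equation}
We picture $s$ as horizontal and $y$ as vertical.

\subsection{Outline of the proof}

By \eqref{eq:flat}, there is a long, almost optimal path $\gamma$ in direction $u$ which first rises and then falls with slope $\theta$. In Step~1 we show that it is nearly straight at all but $O(a)$ of the lengths $2^k$, $k\le Ba$.

We compare $\gamma$ with a dual object. A calibration is a locally computed flow which certifies, up to an error, a lower bound on passage times. Let $\beta_k$ be the least error per unit length for calibrations computed in boxes of length $2^k$. In Step~2 we bound $\beta_k$ between two negative powers of $2^k$.

A straight path has little entropy, so the environment around it is typical. At the scales where $\gamma$ is straight, cheap roads therefore exist in a typical place (Step~3). In Step~4 we cut $\gamma$, insert a fresh slab of weights, and reconnect along roads. This shows that a shortcut at one scale forces an error at every larger scale. In Step~5 we show that, in the absence of shortcuts, flows can be glued along roads into a much better calibration. Thus $\beta_k$ decays either very slowly or very fast, and in Step~6 we see that this contradicts Step~2.

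\subsection{Step 1. A test path and its good scales.}

For large $n$, take the broken line through $0$, $\frac n2(u+\theta v)$ and $nu$, prolonged by $\sqrt n$ at both ends. Divide it into about $n^{1/10}$ segments of comparable lengths, move the division points to the infinite cluster, join consecutive ones by geodesics, and erase loops. Let $\gamma$ be the portion from the last vertex with $s\le0$ to the next vertex with $s\ge n$. By Lemma~\ref{lem:conc} and \eqref{eq:flat}, with probability tending to one, $\gamma$ stays within $o(n)$ of the broken line and
\begin{equation}\label{eq:test}
T(\gamma)\le(g(u)+\Delta)n+o(n).
\end{equation}
Extend $\gamma$ at both ends by rays parallel to $e_1$ which lead away from the slab $0<s<n$. The result is self-avoiding. Let $A_\gamma$ be the set of faces of $\Z^2$ on its right.

Let $\rho=\theta^{-6}$, and let $(z_i)$ be the $\rho g(u)$-skeleton of $\gamma$. Parametrize $\gamma$ continuously by a time $\lambda$, so that $z_i$ is reached at time $i\rho$ and the endpoint within one more step. Let it rest there until the next multiple $n'$ of $2^{Ba}$. By \eqref{eq:flat}, each step increases $s$ by at most $(1+C_F\theta^2)\rho$. With Lemma~\ref{lem:conc}(b), this gives
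\[
|n'-n|\le C_F\theta^2n,\qquad \sum_i|s(z_{i+1})-s(z_i)-\rho|\le C_F\theta^2n .
\]
Write $s(\lambda),y(\lambda)$ for the coordinates at time $\lambda$. Call $\lambda$ \emph{regular} if
\begin{equation}\label{eq:reg}
|s(\lambda')-s(\lambda)-(\lambda'-\lambda)|\le\theta^{1/2}|\lambda'-\lambda|+C_F\rho\qquad\text{for all }\lambda'\in[0,n'].
\end{equation}
By the Hardy--Littlewood maximal inequality, the other times have measure at most $C_F\theta^{3/2}n$.

A \emph{scale} is an integer $k\in[20a,Ba]$. A \emph{$k$-piece} is the restriction of $\gamma$ to a dyadic time interval of length $2^k$. Let $w_k$ be the average oscillation of $y$ over the $k$-pieces, rounded down to a power of two. The oscillation on a union of two adjacent intervals lies between the maximum and the sum of the two oscillations. Since $\gamma$ follows the broken line, we obtain
\begin{equation}\label{eq:w}
w_{k+1}\in\{w_k,2w_k\},\qquad \theta/4\le w_k/2^k\le C_F .
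\end{equation}

Let $L$ be a large absolute power of two, to be fixed in Step~6.

\begin{defin}
Given $k$, put $k^+=k+\log_2L$, and call the $k^+$-pieces long. A long piece is straight if it contains a regular time and, on it, $y(\lambda)$ stays within $w_k$ of the linear interpolation of its end values. The scale $k$ is good if $k^+\le Ba$, $w_{k^+}=Lw_k$, and at most a fraction $1/L$ of the long pieces are not straight.
\end{defin}

For small $\theta$, every time in a long piece containing a regular time satisfies \eqref{eq:reg} with $2^k/4$ in place of $C_F\rho$. We use \eqref{eq:reg} in this form too.

\begin{lem}\label{lem:good}
At most $C_La$ scales are not good.
\end{lem}

\begin{proof}
By \eqref{eq:w}, the scales split into at most $2a$ intervals on which $w_k/2^k$ is constant. Fix one, with least element $k'$, and rescale $y$ so that the constant is $1$. On each $k'$-piece, let $2^{k'}f^1$ be the oscillation of $y$, and let $2^{k'}f^2$ be the oscillation plus the increment. These are functions of time with $0\le f^2\le2f^1$, and $f^1$ has mean less than $2$.

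Let $f^i_k$ be the average of $f^i$ over dyadic intervals of length $2^k$. By Jensen's inequality, the mean of $\exp(-f^i_k)$ is monotone in $k$, and it lies in $[0,1]$. Put $k^-=k-\log_2(64L)$ and let $\epsilon>0$. For all but $C_{L,\epsilon}$ values of $k$ in our interval, $k^-$ and $k^+$ are in the interval and both means change by at most $\epsilon$ between them.

Fix such a $k$. Outside a fraction $1/(4L)$ of the long pieces, $f^1_{k^+}\le8L$. If $\epsilon=\epsilon(L)$ is small, strict convexity of the exponential shows that, outside a further fraction $1/(4L)$, we have $|f^i_{k^-}-f^i_{k^+}|\le1/(4L)$ throughout the piece for $i=1,2$. On a remaining piece, $y$ is within $2^k/2$ of its interpolation at multiples of $2^{k^-}$. Between these times, each of the two functions moves by at most $9L2^{k^-}<2^k/4$. Finally, at most a fraction $C_F\theta^{3/2}\le1/(2L)$ of the long pieces contain no regular time. So $k$ is good.
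\end{proof}

The sequence $(w_k)$ and the set of good scales are random, but they have a number of possible values bounded in $n$. Fix values which occur with probability bounded below along a subsequence of $n$. All statements about $\gamma$ are made on that event, up to events whose probability tends to zero as $n\to\infty$. The numbers $w_k$ and the good scales are thus deterministic from now on.

\subsection{Step 2. Calibrations.}

When working at scale $k$, we divide $s$ by $2^k$ and $y$ by $w_k$, keep the names $(s,y)$, and use the sup-norm distance in these coordinates unless we say otherwise. The points with integer coordinates form a sublattice $\Lambda$ of $\Z^2$. The \emph{blocks} are $\square_x=x+[0,1)^2$ for $x\in\Lambda$. Edges and faces are located at their centers, and are very small compared with a block. Put $N=n/2^k$. A $k$-piece has width at most $2$, and the average height is at most $2$. Hence $\gamma$ lies in a connected set of $CN$ blocks containing the origin.

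A \emph{form} $\sigma$ is an antisymmetric real function on oriented edges. It is \emph{admissible} if $|\sigma(e)|\le t_e$ for all $e$. For a set $\Gamma$ of oriented edges, the \emph{defect}
\[
\D_\sigma(\Gamma)=T(\Gamma)-\sigma(\Gamma)=\sum_{e\in\Gamma}(t_e-\sigma(e))
\]
is then a sum of nonnegative terms. Let $d\sigma$ be the clockwise sum of $\sigma$ around a face. We write $d\sigma(A)$ and $|d\sigma|(A)$ for the sums of $d\sigma$ and $|d\sigma|$ over the faces in $A$. On the dual lattice, $\sigma$ is a flow and $d\sigma$ is its divergence.

For a set $A$ of faces, $\partial A$ is the set of oriented edges with a face of $A$ on the right and a face of $A^c$ on the left. If $A$ is finite or $\sigma$ has finite support, then $\sigma(\partial A)=d\sigma(A)$. Also
\begin{equation}\label{eq:lattice}
\partial(A\cup A')\subset\partial A\cup\partial A',\qquad\partial(A\cap A')\subset\partial A\cup\partial A'.
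\end{equation}

\begin{defin}
A calibration of range $R$ is a bounded admissible random form $\sigma$ which commutes with the translations of $\Z^2$, and for which $\sigma(e)$ is a function of the weights within distance $R$ of $e$. Let $\bar\sigma$ be the linear functional with $\bar\sigma(z'-z)=\pe\sigma(z,z')$ for neighbors $z,z'$. Put
\[
\gap(\sigma)=2^k\big(g(u)-\bar\sigma(u)\big),\qquad
\err_r(\sigma)=\big\|\,|d\sigma|(\square_0)\big\|_r+\gap(\sigma)_++2^k\Delta .
\]
With $p=2.01$, let $\beta_k$ be the infimum of $2^{-k}\err_p(\sigma)$ over calibrations of range one at scale $k$.
\end{defin}

If a construction commutes only with a sublattice of finite index, we \emph{average} it over the cosets of that sublattice. This preserves admissibility and range. All minimizers below are chosen by measurable rules which commute with translations and use only the weights involved.

Every calibration of range $R$ has a decomposition
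\begin{equation}\label{eq:dec}
\sigma=\bar\sigma+\sum_{z\in\Z^2}\xi_z ,
\end{equation}
where the $\xi_z$ are translates of one random form, $\pe\xi_z=0$, and $\xi_z$ is supported within distance $R+1$ of $z$ and depends on weights within $2R+1$ of $z$. To get it, reveal the blocks in lexicographic order, write $\sigma-\bar\sigma$ as the sum of its martingale differences, and average this identity over the cosets of $\Lambda$. For a region $D$, let $Z(D)$ be the sum over $z\in D$ of the total mass of $|d\xi_z|$. Conditional expectation commutes with $d$, so for every set $A$ of faces,
\begin{equation}\label{eq:Z}
\sum_{z\in D}|\xi_z(\partial A)|\le Z(D),\qquad \|Z(\square_0)\|_p\le C_R\big\|\,|d\sigma|(\square_0)\big\|_p .
\end{equation}

For $z$ near $\gamma$ we have $\xi_z(\gamma)=\xi_z(\partial A_\gamma)$, apart from a number of terms near the ends which is bounded in $n$. By \eqref{eq:test},
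\begin{equation}\label{eq:flux}
0\le\D_\sigma(\gamma)\le(\gap(\sigma)+2^k\Delta)N-\sum_{z\text{ near }\gamma}\xi_z(\partial A_\gamma)+o(N).
\end{equation}
At every scale, Lemma~\ref{lem:animal} and \eqref{eq:Z} now give
\begin{equation}\label{eq:crude}
\D_\sigma(\gamma)\le C\err_p(\sigma)N,\qquad|\gap(\sigma)|\le C\err_p(\sigma)\qquad\text{if $\sigma$ has range one.}
\end{equation}

\begin{lem}\label{lem:apriori}
At all scales, $2^{-5k}\le\beta_k\le2^{-k/16}$ and $\beta_{k+1}\le2\beta_k$.
\end{lem}

\begin{proof}
The last inequality holds because a block of scale $k+1$ consists of at most four blocks of scale $k$. Write $r=2^k$.

For the upper bound, put $\ell'=(1-r^{-1/15})\ell$. Let $f(z)$ be the minimum of $T(\Gamma)-\ell'(z-z')$ over vertices $z'$ and paths $\Gamma$ from $z'$ to $z$ contained in $\{\|\cdot-z\|\le r^{1/3}\}$. Then $-C_Fr^{1/3}\le f\le0$. By Lemma~\ref{lem:conc}(a), with probability at least $1-e^{-r^{c_F}}$, every such path which leaves the ball of half the radius has value at least $c_Fr^{4/15}-C_Fr^{2/9}>0$. In that case an optimal path for $z$, extended by one edge, is a competitor for each neighbor of $z$. So the form
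\[
(z,z')\mapsto\ell'(z'-z)+f(z')-f(z)
\]
is admissible at a given edge with probability at least $1-2e^{-r^{c_F}}$. It has mean $\ell'$ and no divergence. Set it to zero wherever it is not admissible. Since $w_k\ge r^{0.9}$, the result has range one, and $\beta_k\le C_Fr^{-1/15}+\Delta\le r^{-1/16}$.

For the lower bound, let $\sigma$ have range one. By \eqref{eq:hi}, \eqref{eq:test} and Lemma~\ref{lem:conc}(a), $\gamma$ has at least $c_Fn$ hi-mode edges. They meet at least $c_FN/r$ blocks. Take such an edge $e$ away from the ends of $\gamma$, and let $D$ be the $3$-neighborhood of its block. Resample $t_e$ conditioned to be at most $d_0$, and let $\sigma^e$ be the new value of $\sigma$. The new defect of $\gamma\cap D$ is nonnegative, and $\sigma^e-\sigma$ is supported well inside $D$. Therefore
\[
d_1-d_0\le\D_\sigma(\gamma\cap D)+|d\sigma|(D)+|d\sigma^e|(D).
\]
Average the last term over the resampling, and bound it by its sum over all $e$ in the block. This gives a local variable of $L^p$ norm at most $C_Fr^2\err_p(\sigma)$. Summing over the blocks and using Lemma~\ref{lem:animal} and \eqref{eq:crude}, we get $c_FN/r\le C_Fr^2\err_p(\sigma)N$. Hence $\beta_k\ge c_Fr^{-4}\ge r^{-5}$.
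\end{proof}

\subsection{Step 3. Cheap roads at good scales.}

Throughout Steps~3--5, $k$ is a good scale. We use the constants
\[
H=5000,\qquad S=100H,\qquad J=1000S .
\]

Cut $\gamma$ into \emph{parts}: the straight long pieces, and the $k$-pieces of the other long pieces, which we call short parts. There are at most $3N/L$ parts. The \emph{rise} of a piece is $\max_{\lambda\le\lambda'}(y(\lambda')-y(\lambda))$, and its \emph{fall} is defined symmetrically. The \emph{record} of $\gamma$ lists its two endpoints and, for each part in order, its type and the blocks of its endpoints. For a short part it also says whether there is a regular time, and lists the blocks of a highest point, of a lowest point, and of pairs of points realizing the rise and the fall. This is a list of $O(N/L)$ blocks whose successive distances add up to $O(N)$. So there are at most $\exp(CN(\log L)/L)$ possible records.

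Each part, together with its end blocks, lies in the $5$-neighborhood of a segment read off from the record: a chord for a straight part, and a vertical segment for a short one. Let $U$ be the union of the blocks meeting these convex neighborhoods. It is connected and has at most $CN$ blocks. Two paths with the same record are homotopic inside $U$, so the record determines $A_\gamma\setminus U$.

\begin{lem}\label{lem:lln}
For each record, let variables $\zeta_x$ be given for some of the $x\in\Lambda$ within distance $R$ of $U$. Suppose that $|\zeta_x|\le\zeta^*_x$ for a stationary field $\zeta^*$ not depending on the record, and that $\zeta_x,\zeta_x^*$ are functions of the weights within distance $R$ of $x$. With probability tending to one, simultaneously for all records,
\[
\Big|\sum_x(\zeta_x-\pe\zeta_x)\Big|\le\varepsilon_R(L)\|\zeta_0^*\|_pN,
\]
where $\varepsilon_R(L)$ depends only on $R,L$ and tends to zero as $L\to\infty$.
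\end{lem}

\begin{proof}
Normalize $\|\zeta^*_0\|_p=1$. By Lemma~\ref{lem:animal}, the variables $\zeta_x\one_{\{\zeta^*_x>M\}}$ and their means contribute at most $C_RM^{1-p/2}N$. For a fixed record, split the remaining variables into $C_R$ independent families. By Hoeffding's inequality, their centered sum exceeds $\epsilon N$ in absolute value with probability at most $C_R\exp(-c_R\epsilon^2N/M^2)$. Take $M$ large, then $L$ large, and sum over records.
\end{proof}

A \emph{bump} at $0$ is a set $A$ of faces with
\[
\{|s|\le1,\ y\le1\}\subset A\subset\{y\le H-|s|/10\}.
\]
Its cost is the defect of the part of $\partial A$ within distance $30H$ of $0$. Bumps at other points are defined by translation. For a calibration $\sigma$, let $W_x$ be the least cost of a bump at $x$.

\begin{prop}\label{prop:roads}
Given $R,M\ge1$, the following holds for all sufficiently large $L$. If $\sigma$ has range $R$, $\err_1(\sigma)\le b$ and $\err_p(\sigma)\le Mb$, then $\pe[W_0\wedge Mb]\le Cb$.
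\end{prop}

\begin{proof}
We first show that
\begin{equation}\label{eq:fine}
\D_\sigma(\gamma)\le CbN .
\end{equation}
In \eqref{eq:flux}, let $z$ range over the blocks within distance $R+3$ of $U$. The sum there equals
\[
d\sigma(A_\gamma\cap U)+\sum_zd\xi_z(A_\gamma\setminus U).
\]
The first term is bounded in absolute value by $|d\sigma|(U)$. For a fixed record this has mean at most $CbN$, and the other terms have mean zero. Lemma~\ref{lem:lln} gives \eqref{eq:fine}.

A \emph{run} is one of the following oriented segments, read off from the record: the chord of a straight part, or the vertical segment given by the rise or fall of a short part with a regular time, provided its length is at least $10S$. A subpath of $\gamma$ follows each run from end to end, within Euclidean distance $5$ in the present coordinates. We claim that for each of the slope ranges
\[
[1/5,+\infty],\qquad[-\infty,-1/5],\qquad[-9,9],
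\]
the runs with slope in that range have total length at least $N/5$.

The long pieces have average oscillation in $[L,2L)$. So at least half of them are straight with slope in $[-9,9]$, which settles the third range. On any piece, the oscillation is at most twice the rise minus the increment. The increments add up to $o(N)$, so the long pieces have total rise at least $0.49N$. Rise is subadditive, so the same holds for the parts. Straight parts of slope below $1/5$ contribute at most $0.21N$. Short parts of rise at most $11S$ contribute at most $CN/L$. Short parts with no regular time contribute at most $C_F\theta^{1/2}N$, since each has height at most $C_F/\theta$. This settles the first range, and the second is symmetric.

For an angle $\phi\in[-\pi/2,\pi/2]$, consider the line through $x$ in direction $\phi$, and the sets of faces which agree with the half-plane on its right except within Euclidean distance $10$ of the line. Let $V_x(\phi)$ be the least defect, within distance $S$ of $x$, of the boundary of such a set. Suppose $x\in\Lambda$ is within distance $1$ of a run of direction $\phi$, and at least $3S$ from its ends. A simple arc of $\gamma$ then crosses the strip of half-width $2S$ about $x$ perpendicular to the run. The faces on its right show that $V_x(\phi)$ is at most the defect of $\gamma$ within distance $S$ of $x$.

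By \eqref{eq:reg}, a ball of radius $4S$ meets at most $C$ runs. For each slope range, we can thus select from the record $cN$ such points $x$ at mutual distances at least $3S$. By \eqref{eq:fine} and Lemma~\ref{lem:lln}, each range contains a deterministic direction $\phi_i$ with $\pe[V_0(\phi_i)\wedge Mb]\le Cb$.

Let $x_i\in\Lambda$ be closest to $20(-\sin\phi_i,\cos\phi_i)$, and intersect the three sets realizing $V_{x_i}(\phi_i)$. The $i$th set contains $\{y\cos\phi_i-s\sin\phi_i\le9\}$ and is contained in $\{y\cos\phi_i-s\sin\phi_i\le31\}$. The first two force $y\le-|s|/10$ when $|s|\ge400$, and the third forces $y\le4000$ when $|s|\le400$. So the intersection is a bump at $0$, and $W_0\le\sum_iV_{x_i}(\phi_i)$ by \eqref{eq:lattice}.
\end{proof}

For a $\frac1{20}$-Lipschitz function $\varphi$, the \emph{road} $\road_\varphi$ is the union of the cheapest bumps at the points $(i,\lfloor\varphi(i)\rfloor)$, $i\in\Z$, which we call its apexes. We have
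\begin{equation}\label{eq:road}
\{y\le\varphi(s)-1\}\subset\road_\varphi\subset\{y\le\varphi(s)+H\}.
\end{equation}
A bump reaches above $\varphi-2$ only within distance $21H$ of its apex. Hence, in any region, the road is determined by the bumps with apex within $30H$ of the region. The defect of $\partial\road_\varphi$ in the region is at most the sum of $W_x$ over those apexes.

\subsection{Step 4. Surgery.}

In this step and the next, $\sigma$ is a calibration of range one with $\err_p(\sigma)\le1$. This is only a choice of units, since we may multiply the weights, the forms, $g$ and $\Delta$ by a common factor without changing $\gamma$. The symbols $W,\road,\xi,Z$ refer to $\sigma$. By \eqref{eq:Z}, \eqref{eq:crude} and Proposition~\ref{prop:roads},
\begin{equation}\label{eq:unit}
|\gap(\sigma)|\le C,\qquad\|Z(\square_0)\|_p\le C,\qquad\pe[W_0\wedge M]\le C
\end{equation}
for any $M$ chosen before $L$.

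For a vertical slab $D$ and a set $A$ of faces with $\partial A$ bounded near $D$, define
\[
X_D(A)=\D_\sigma(\partial A\cap D)+\sum_{z\in D}\xi_z(\partial A).
\]
By \eqref{eq:dec},
\begin{equation}\label{eq:X}
T(\partial A\cap D)=X_D(A)+\bar\sigma(\partial A\cap D)+\text{side terms},
\end{equation}
where the side terms depend only on $A$ and the weights within distance $5$ of the two sides of $D$, and commute with translations.

Let $l,h$ be integers with $S\le h\le l/40$, and let $Q=[-l,l]\times[-h,h]$. Let $\mathcal A$ be the family of sets of faces which agree with the horizontal road $\road_0$ outside $Q$, and write $X=X_{\{|s|\le l+4\}}$. For members of $\mathcal A$, differences of $X$ equal differences of $T(\partial A)$. Apply the max-flow min-cut theorem on the dual lattice, with the faces outside $Q$ as sources or sinks according to whether they lie in $\road_0$. It gives an admissible form $\tau$ with no divergence in $Q$ and no defect on the boundary of a minimizer of $X$. Thus
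\begin{equation}\label{eq:mf}
d\tau=0\text{ in }Q,\qquad\D_\tau(\partial A)=X(A)-\min_{\mathcal A}X\quad\text{for }A\in\mathcal A .
\end{equation}
We measure the best shortcut in $Q$ by
\[
G=2l\gap(\sigma)-\min_{\mathcal A}X .
\]
Put $Z^\circ=Z(\{|s|\le l-S,\ |y|\le h+4\})$, and let $Q^{\rm end}=\{l-S<|s|\le l+4,\ |y|\le h+4\}$. By \eqref{eq:Z},
\begin{equation}\label{eq:dom}
-\min_{\mathcal A}X\le Z^\circ+Z(Q^{\rm end}).
\end{equation}

The next lemma bounds $G$ using a calibration at a larger scale $j$. It assumes nothing about the scales in between, or about the goodness of $j$.

\begin{lem}\label{lem:surgery}
Let $j>k$ be a scale with $w_j\ge lw_k$, and put $K=2^{j-k}$. Let $\hat\sigma$ be a calibration of range one at scale $j$, with $\err_p(\hat\sigma)\le\hat b$ at that scale. Let $\epsilon\in(0,1)$, and let $L$ be large in terms of $\epsilon$. There are events $\mathcal H,\mathcal J$ with the following properties.
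\begin{enumerate}
\item[(a)] $\mathcal H$ is independent of $(G,Z^\circ)$, and neither event involves the weights on which $Z^\circ$ depends.
\item[(b)] $\prob(\mathcal J^c\mid\mathcal H)\le\epsilon$ and $\prob(\mathcal H)\ge cK^{-2}$. If $L$ is also large in terms of $K$, then $\prob(\mathcal H)\ge c$.
\item[(c)] On $\mathcal H\cap\mathcal J$ we have $G\le C/\epsilon+C\hat b+\hat Z_*$. Here $\hat Z_*$ is the value of the function $\hat Z$ of $\hat\sigma$ on a ball about $0$ of radius $C$ at scale $j$, so that $\|\hat Z_*\|_p\le C\hat b$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $l'=l+400S$, and note that $l'\le CK$. From the weight configuration $\omega$, form $\omega^\flat$ by deleting the slab $-l'\le s<l'$ and translating the two remaining halves horizontally by $\pm l'$. It is i.i.d.\ and independent of the deleted slab. Let
\[
D_0=\{l-30H\le|s|\le l'+4S,\ |y|\le30S\},\qquad
\mathcal J=\Big\{Z(D_0)+\sum_{x\in\Lambda\cap D_0}W_x\le C_0/\epsilon\Big\}.
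\]
The number of blocks meeting $D_0$ is an absolute constant, so $\prob(\mathcal J^c)\le C\epsilon/C_0$ by \eqref{eq:unit}. Let $\mathcal H$ be the event that $\prob(\mathcal J^c\mid\omega^\flat)\le\epsilon$ and that, in $\omega^\flat$, some set $A^\flat$ of faces satisfies the following.
\begin{enumerate}
\item[(H1)] For some $|\alpha|\le9$, in the slab $|s|\le4S$ it agrees with $\{y\le\alpha s\}$ except within vertical distance $H$ of the line $y=\alpha s$. Moreover,
\[
\D_\sigma(\partial A^\flat\cap\{|s|\le3S\})+Z(\{|s|\le3S,\ |y|\le30S\})\le C_1 .
\]
\item[(H2)] In the coordinates of scale $j$, in the slab $|s|\le20$, it contains every face with $y\le-C_1$ and no face with $y\ge C_1$. Moreover, in these coordinates,
\[
\D_{\hat\sigma}(\partial A^\flat\cap\{|s|\le10\})+\hat Z(\{|s|\le10,\ |y|\le C_1+3\})\le C_2\hat b .
\]
\end{enumerate}
Here $C_0,C_1,C_2$ are large absolute constants. Part (a) and the first claim of (b) are immediate from the definitions.

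\emph{The probability of $\mathcal H$.} Regard $\mathcal H$ as a property of the configuration $\omega^\flat$. It involves only the weights within distance $C$ of $0$ at scale $j$. We test its translates in the environment of $\gamma$, with $A_\gamma$ as the witness. Choose points of $\Lambda$ within distance $1$ of the middle thirds of the runs of slope in $[-9,9]$, with distinct $s$-coordinates, at least $30K$ from the sides of the slab $0\le s\le N$. By \eqref{eq:reg}, we can find $N/10$ of them, and the geometric condition in (H1) holds at each.

Again by \eqref{eq:reg}, the slab in (H2) around such a point meets only $50$ consecutive $j$-pieces. The $j$-pieces have average height at most $2$ at scale $j$. By Markov's inequality, the geometric condition in (H2) fails at a small fraction of our points when $C_1$ is large. By \eqref{eq:crude} and Lemma~\ref{lem:animal}, used at scales $k$ and $j$, the displayed quantities in (H1) and (H2) have averages at most $C$ and $C(C_1)\hat b$ over our points. So these conditions also fail at a small fraction, if $C_1$ and then $C_2$ are large. Last, the condition on $\prob(\mathcal J^c\mid\omega^\flat)$ has range $C$ at scale $k$ and fails with probability at most $C/C_0$. By Lemma~\ref{lem:animal}, it fails at a small fraction when $C_0$ is large.

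Thus the translate of $\mathcal H$ occurs at $N/20$ of our points. If $L$ is large in terms of $K$, Lemma~\ref{lem:lln} gives $\prob(\mathcal H)\ge c$. In general, these points occupy at least $cN/K$ blocks of scale $j$. A given such block contains a point of $\Lambda$ where the translate occurs with probability at most $K^2\prob(\mathcal H)$. Lemma~\ref{lem:animal} at scale $j$ gives $K^2\prob(\mathcal H)\ge c$.

\emph{The reconnection.} On $\mathcal H\cap\mathcal J$ we build a set $A$ of faces in $\omega$. We describe its left half; the right half is symmetric. Let $A'$ be $A^\flat$ translated by $-l'$, and put $s_0=-l'-2S$. Let $\varphi$ equal $-2\alpha S$ for $s\le-l'$, then move to $0$ with slope $\pm1/20$ and stay there. Put
\[
\varphi^\pm(s)=\varphi(s)\pm\big(3H-(s-s_0)/20\big)_+ .
\]
By \eqref{eq:road} and (H1), the set $(A'\cap\road_{\varphi^+})\cup\road_{\varphi^-}$ equals $A'$ near $s=s_0$. It equals $\road_\varphi$ for $s\ge s_0+S$, and $\road_0$ for $s\ge-l-S$. Let $A$ be $A'$ for $s\le s_0$, this set for $s_0\le s<-l$, and a minimizer of $X$ in $\mathcal A$ for $|s|\le l$.

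Let $D=\{|s|\le10K+l'\}$ and $D^\flat=\{|s|\le10K\}$. Subtract \eqref{eq:X} for $(\omega^\flat,A^\flat,D^\flat)$ from \eqref{eq:X} for $(\omega,A,D)$. The side terms cancel. The sum of the edge vectors of the boundary increases by $2l'2^ku$, because the boundary crosses each side of the slab a net number of one time. We can do the same with $\hat\sigma$, and the difference of passage times is the same in both computations. Therefore
\[
X_D(A)-X_{D^\flat}(A^\flat)-2l'\gap(\sigma)=\hat X_D(A)-\hat X_{D^\flat}(A^\flat)-\frac{2l'}K\gap(\hat\sigma),
\]
where the terms with $A^\flat$ are evaluated in $\omega^\flat$. By (H2) and nonnegativity of defects, the right side is at least $-\hat Z_*-C\hat b$. On the left, the terms with $|s|>l'+3S$ cancel against those with $|s|>3S$ in $\omega^\flat$. The edges of $\partial A^\flat$ retained in $\partial A$ are far enough from the cut to keep their $\sigma$-defects. By \eqref{eq:lattice}, (H1) and the definition of $\mathcal J$,
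\[
X_D(A)-X_{D^\flat}(A^\flat)\le\min_{\mathcal A}X+C_1+2C_0/\epsilon .
\]
Since $|(l'-l)\gap(\sigma)|\le C$, this proves (c).
\end{proof}

\subsection{Step 5. Improving a calibration.}

\begin{prop}\label{prop:improve}
There is an absolute integer $k_0$ such that, for every $\delta>0$, one can choose $m\ge k_0$ and $L\ge2^m$, depending only on $\delta$, with the following property. Let $k$ be good and $b>\beta_k$. Suppose that either
\begin{enumerate}
\item[(i)] $\beta_{k+i}<2^{-i/100}b$ for $0\le i\le m$, or
\item[(ii)] $\beta_j<2^{-4(j-k)}b$ for some scale $j\ge k+m$.
\end{enumerate}
Then $\beta_{k+k_0}\le\delta b$.
\end{prop}

We may assume that $\delta$ is small, and it suffices to obtain $C\delta b$. Choose units in which $2^kb=1$, and fix $\sigma$ as in Step~4. Since $k$ is good, $w_{k+i}=2^iw_k$ for $i\le m$. Since every $\beta_j$ is at least $\Delta$, both hypotheses give $2^k\Delta\le2^{-m/100}$. For $l\le2^m$ and $L$ large, Lemma~\ref{lem:surgery} applies as follows:
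\begin{equation}\label{eq:cases}
\begin{array}{llll}
\text{case (i):}&K\text{ any power of two in }[l,2^m],&\hat b=K^{0.99},&\prob(\mathcal H)\ge c;\\[2pt]
\text{case (ii):}&\text{some }K\ge2^m,&\hat b=K^{-3},&\prob(\mathcal H)\ge cK^{-2}.
\end{array}
\end{equation}
We need three lemmas. In the first two, $m$ and then $L$ are taken large in terms of the given parameters. The first says that large shortcuts are negligible.

\begin{lem}\label{lem:rare}
Given $l,h,\delta$, there is $M'$ depending only on them such that $\|(G\wedge Z^\circ-M')_+\|_p\le\delta$.
\end{lem}

\begin{proof}
Take $M'\ge C/\epsilon+C\hat b$, and let $\mathcal I$ be an event not involving the weights on which $Z^\circ$ depends. Conditioning on $\mathcal H$ and using Lemma~\ref{lem:surgery}, we obtain
\[
\pe(G\wedge Z^\circ-M')_+^p\le\pe(Z^\circ)^p\Big(\epsilon+\frac{\prob(\mathcal I^c)}{\prob(\mathcal H)}\Big)+\frac{\pe[\hat Z_*^p;\ Z^\circ>M',\ \mathcal I]}{\prob(\mathcal H)} .
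\]
We have $\pe(Z^\circ)^p\le C_l$, and we fix $\epsilon$ small. In case (ii), let $\mathcal I$ be the whole space. The last term is at most $CK^{2-3p}$, which is small for large $m$.

In case (i), let $\mathcal I$ be the event that every translate of $Z^\circ$ by an $x\in\Lambda$ at distance between $3l$ and $K$ from $0$ is at most $M'$. Consider the $K^2$ translates of $\{Z^\circ>M'\}\cap\mathcal I$ by the points of $\Lambda\cap[0,K)^2$. At most $C_l$ of them occur together. The corresponding translates of $\hat Z_*$ are all bounded by one variable of $L^p$ norm at most $C\hat b$. By stationarity, the last term is at most $C_lK^{0.99p-2}$. Since $0.99p<2$, we can fix $K$ to make it small. Finally, $\prob(\mathcal I^c)\le C_lK^2/M'$, and we take $M'$ large.
\end{proof}

The second lemma makes the error small in $L^1$, at the price of a long range.

\begin{lem}\label{lem:ties}
Given $\delta'>0$, there is a calibration $\sigma'$ with $\err_1(\sigma')\le\delta'$, whose range and $\err_p$ are bounded in terms of $\delta'$ only.
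\end{lem}

\begin{proof}
Let $h$ be a large power of two and $l=h^{10}$. Use Lemma~\ref{lem:surgery} with $\epsilon=l^{-1/2}$, and with $K=l$ in case (i). By \eqref{eq:dom}, $\|G_+\|_2\le Clh$. Conditioning on $\mathcal H$ and using \eqref{eq:cases} gives
\begin{equation}\label{eq:EG}
\pe G_+\le Clh\sqrt\epsilon+C/\epsilon+C\hat b/\prob(\mathcal H)\le Cl^{0.99}.
\end{equation}

Let $\varphi(s)=\min\{h-2H,(l-S-|s|)_+/20\}$. The roads $\road_{\pm\varphi}$ belong to $\mathcal A$. The set $P=\road_\varphi\setminus\road_{-\varphi}$ lies in $Q$, and covers it apart from a deterministic region of area at most $Cl$. Let $\mathcal G$ be the event that, within distance $2l$ of $0$, all $W_x$ with $x\in\Lambda$ are at most $l^5$ and all weights are below a deterministic bound. By \eqref{eq:unit}, we can choose this bound so that $\prob(\mathcal G^c)\le l^{-2}$. Its only purpose is to keep our forms bounded.

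With $\tau$ from \eqref{eq:mf}, let $\psi=(\tau-\sigma)\one_{\mathcal G}$ on edges having both faces in $P$, and $\psi=0$ elsewhere. Add to $\sigma$ the translates of $\psi$ corresponding to a tiling of the plane by copies of $Q$, and average. This gives a calibration $\sigma'$ of range at most $Cl$.

\emph{Divergence.} On $\mathcal G$, before averaging, the total absolute divergence in $Q$ is at most $|d\sigma|(Q\setminus P)+\sum_{e\in\partial P}|\tau(e)-\sigma(e)|$. On any oriented edge, $|\tau-\sigma|$ is at most the sum of the two defects. By \eqref{eq:mf}, the sum over $\partial P$ is therefore at most
\[
\sum_\pm\Big(\D_\sigma(\partial\road_{\pm\varphi}\cap Q)+X(\road_{\pm\varphi})+G+Cl\Big).
\]
By \eqref{eq:unit} and \eqref{eq:EG}, this has expectation at most $Cl$ on $\mathcal G$. Since $Q$ has area $4lh$, we get $\pe|d\sigma'|(\square_0)\le C/h$. The same bounds give $\|\,|d\sigma'|(\square_0)\|_p\le C_l$.

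\emph{Gap.} The difference $\bar\sigma'-\bar\sigma$ is the mean of $\psi$ per vertex of the tile. Slicing horizontally, we obtain
\begin{equation}\label{eq:slice}
\gap(\sigma')=\gap(\sigma)-\frac1{4lh}\int_{-h}^h\pe\,\psi(\partial\{y\le t\})\,dt .
\end{equation}
Let $A_t=(\{y\le t\}\cup\road_{-\varphi})\cap\road_\varphi$, which is in $\mathcal A$, and let $D=\{|s|\le l+4\}$. The set $\partial A_t\cap D$ consists of the edges of $\partial\{y\le t\}$ with both faces in $P$, and a set $\Gamma_t\subset\partial\road_\varphi\cup\partial\road_{-\varphi}$. By \eqref{eq:mf},
\[
(\tau-\sigma)(\partial A_t\cap D)=\min_{\mathcal A}X-\sum_{z\in D}\xi_z(\partial A_t).
\]
Also $(\tau-\sigma)(\Gamma_t)\le\D_\sigma(\Gamma_t)$. So on $\mathcal G$,
\[
\psi(\partial\{y\le t\})\ge2l\gap(\sigma)-G-\sum_{z\in D}\xi_z(\partial A_t)-\D_\sigma(\Gamma_t).
\]
Suppose that $|t|\le h-S$. In the slab $|s|\le l-22h$, the set $A_t$ is $\{y\le t\}$ and $\Gamma_t$ is empty. The terms $\xi_z(\partial\{y\le t\})$ have mean zero, and restricting to $\mathcal G$ changes the mean of their sum by at most $Cl\,\prob(\mathcal G^c)^{1/2}\le C$. The two end regions contribute at most $Ch^2$ in expectation. Hence the integrand in \eqref{eq:slice} is at least $2l\gap(\sigma)-Cl^{0.99}$. For the other values of $t$, which have measure $2S$, it is at least $-Cl$. Thus $\gap(\sigma')\le C(l^{-0.01}+1/h)$. Take $h$ large, and then $m$ large.
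\end{proof}

The third lemma is deterministic. It says that two forms nearly agree where two cheap boundaries enclose a region.

\begin{lem}\label{lem:compare}
Let $\tau,\tau'$ be admissible, and let $A,A'$ be sets of faces with $P=A\setminus A'$ finite. Let $\Gamma$ consist of the edges of $\partial A$ bordering a face outside $A'$, and $\Gamma'$ of the edges of $\partial A'$ bordering a face of $A$. Then
\[
\sum_{e\in\Gamma\cup\Gamma'}|\tau(e)-\tau'(e)|\le C\big(\D_\tau(\Gamma)+\D_{\tau'}(\Gamma')+|d\tau|(P)+|d\tau'|(P)\big).
\]
\end{lem}

\begin{proof}
If $e\in\partial P$, then either $e\in\Gamma$ or its reversal $-e$ is in $\Gamma'$. Accordingly, $(\tau-\tau')(e)$ is at least $-\D_\tau(e)$ or $-\D_{\tau'}(-e)$. These numbers add up to $d\tau(P)-d\tau'(P)$, so the sum of their absolute values obeys the stated bound. An edge of $\Gamma\cup\Gamma'$ which is not in $\partial P$ with either orientation lies in $\Gamma\cap\Gamma'$. There $|\tau(e)-\tau'(e)|\le\D_\tau(e)+\D_{\tau'}(e)$.
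\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:improve}]
A \emph{cap} is a set of faces which agrees with $\{y\le2J-|s|/20\}$ except within vertical distance $J$ of its boundary. A \emph{cup} is defined in the same way from $\{y\le-2J+|s|/20\}$. Let $\mathcal B=[-400J,400J]^2$ and
\[
Y=\min\big\{\D_\tau(\partial A^\wedge\cap\mathcal B)+\D_\tau(\partial A^\vee\cap\mathcal B)+|d\tau|(\mathcal B)\big\},
\]
the minimum being over admissible forms $\tau$, caps $A^\wedge$ and cups $A^\vee$. This depends only on the weights within distance $401J$ of $0$.

\emph{The minimum is small.} Fix $M$ with $M^{1-4/p}\le\delta$. Call $x\in\Lambda$ bad if $W_x+Z(\square_x)>M$, an event of probability at most $C/M$. Let $E$ be the event that, within distance $2000J$ of $0$, there are no five bad points at mutual distances at least $S$, and all weights are below a deterministic bound. We take this bound so large that it does not affect the estimates. Among five such points, at least four have badness events independent of one another and of $|d\sigma|$ in any given block. Therefore, for all $x$,
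\begin{equation}\label{eq:fail}
\big\|(M+|d\sigma|(\square_x))\one_{E^c}\big\|_p\le CM^{1-4/p}\le C\delta .
\end{equation}
We claim that
\begin{equation}\label{eq:Y}
\|Y\one_E\|_p\le C\delta .
\end{equation}

Take $l=1000J$ and $h=25J$. Let $\varphi(s)=2J-|s|/20$ for $|s|\le450J$, and beyond this let $\varphi$ return to $0$ with slope $\pm1/20$ and stay there. On $E$, the nearby bad points lie in four balls of radius $S$. We translate the construction of Step~4 by some $x\in\Lambda$ within distance $J/4$ of $0$. First choose the horizontal coordinate of $x$ so that $Q^{\rm end}$ meets no bad block. Then choose the vertical coordinate so that the graphs of $\pm\varphi$ stay at distance $2H$ from the four balls. Each choice excludes at most $30S$ values.

In $\mathcal B$, the translated roads $\road_{\pm\varphi}$ are a cap and a cup, and $X(\road_{\pm\varphi})\le CM$. By \eqref{eq:mf} and \eqref{eq:dom}, $Y\le CM+2(G\wedge Z^\circ)$ for this translate. There are at most $C$ possible translates, so Lemma~\ref{lem:rare} gives $M''$, depending only on $\delta$, such that $\|(Y\one_E-M'')_+\|_p\le C\delta$.

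Now take $\sigma'$ from Lemma~\ref{lem:ties}, and use it and its own roads as competitors for $Y$. Proposition~\ref{prop:roads} for $\sigma'$ gives $\pe[Y\wedge1]\le C\delta'$. With $\delta'=(\delta/M'')^p$, we get $\|Y\wedge M''\|_p\le C\delta$. This proves \eqref{eq:Y}, and $m$ and $L$ can now be fixed.

\emph{Gluing.} For $z\in\Z^2$, let $E_z,Y_z$ be the translates of $E,Y$, and let $\tau_z,A_z^\wedge,A_z^\vee$ be the minimizers. The lens $P_z=A_z^\wedge\setminus A_z^\vee$ contains $z+[0,1)^2$ and is contained in $z+\{|y|\le3J-|s|/20\}$. Label each face by the lexicographically first $x\in\Lambda$ such that $E_x$ occurs and the face is in $P_x$. If there is none, use the label $\infty$, and put $\tau_\infty=\sigma$. On each edge let $\tilde\sigma=\tau_x$, where $x$ is the label of one of its two faces, chosen by a fixed rule. This form is bounded and admissible, and its range is an absolute constant.

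Put
\[
\Xi_z=Y_z\one_{E_z}+\sum_x\Big(Y_x\one_{E_x}+\big(M+|d\sigma|(z+\mathcal B)\big)\one_{E_x^c}\Big),
\]
where the sum is over $x\in\Lambda$ within distance $200J$ of $z$. By \eqref{eq:fail} and \eqref{eq:Y}, $\|\Xi_z\|_p\le C\delta$. Let $\Gamma_z$ be the part of $\partial A_z^\wedge\cup\partial A_z^\vee$ within horizontal distance $100J$ of $z$. We claim that on $E_z$,
\begin{equation}\label{eq:match}
\sum_{e\in\Gamma_z}\ \sum_{x\text{ a label of a face at }e}|\tau_z(e)-\tau_x(e)|\le C\,\Xi_z .
\end{equation}

Consider the edges of $\partial A_z^\wedge$; those of $\partial A_z^\vee$ are symmetric. For a finite label $x$, the edges in question border a face outside $A_x^\vee$. We apply Lemma~\ref{lem:compare} to $A_z^\wedge$ and $A_x^\vee$. Here $y(z)-y(x)\le8J$, so all edges and faces in that lemma satisfy $|s-s(z)|+|s-s(x)|\le300J$. They lie in both $z+\mathcal B$ and $x+\mathcal B$, and we get the bound $C(Y_z+Y_x)$. The label $\infty$ occurs only in blocks $\square_x$ where $E_x$ fails. For this label we use instead a road of $\sigma$ which is a cup centered at $z-(0,10J)$. On $E_z$ we can shift it, as above, to avoid the bad points, so that its defect in $z+\mathcal B$ is at most $CM$. It passes below the edges in question, and Lemma~\ref{lem:compare} gives the bound $C(Y_z+M+|d\sigma|(z+\mathcal B))$. This proves \eqref{eq:match}.

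If two adjacent faces have different labels and $x$ is the earlier one, their common edge is on the boundary of $P_x$, and so belongs to $\Gamma_x$ with some orientation. On a face with label $x$, $d\tilde\sigma$ differs from $d\tau_x$ only through such edges. By \eqref{eq:match}, $\|\,|d\tilde\sigma|(\square_0)\|_p\le C\delta$. Let $\sigma^*$ be the average of $\tilde\sigma$ over the cosets of $\Lambda$. It is a calibration of range $C$. Since \eqref{eq:match} holds for every $z\in\Z^2$,
\begin{equation}\label{eq:new}
\big\|\,|d\sigma^*|(\square_0)\big\|_p\le C\delta,\qquad\pe\big[\D_{\sigma^*}(\Gamma_0)\one_{E_0}\big]\le C\delta .
\end{equation}

\emph{The new gap.} Call $x\in\Lambda$ usable if $E_x$ occurs and $\D_{\sigma^*}(\Gamma_x)\le C_3\delta$. These events have an absolute range of dependence. Their probability is as close to one as we wish, for a large absolute $C_3$ and small $\delta$. Declare $(i,i')\in\Z^2$ occupied if all points of $\Lambda$ within distance $200$ of $(100i,i')$ are usable. By \cite{LSS}, the occupied sites dominate independent site percolation of density close to one. By \cite{DDGHS}, such a percolation a.s.\ contains the graph of a function $\Z\to\Z$ with steps of size at most one, whose values have uniform exponential tails. Interpolating, we get a $\frac1{100}$-Lipschitz function $\varphi$ with $\varphi(s)=o(|s|)$ such that all points $(i,\lfloor\varphi(i)\rfloor)$ are usable.

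Let $A$ be the union of the caps $A^\wedge_x$ at these points. It contains $\{y\le\varphi+J-2\}$, so $\partial A$ is contained in the union of the corresponding sets $\Gamma_x$. By \eqref{eq:dec} and \eqref{eq:Z} for $\sigma^*$, \eqref{eq:new} and Lemma~\ref{lem:animal},
\[
T(\partial A\cap\{0\le s\le N\})\le2^k\bar\sigma^*(u)N+C\delta N+o(N).
\]
These edges contain a path between points within $o(N)$ of $0$ and of $N2^ku$. By Lemma~\ref{lem:conc}(a), its passage time is at least $2^kg(u)N-o(N)$. Hence $\gap(\sigma^*)\le C\delta$.

Choose the absolute constant $k_0$ so that $\sigma^*$ has range at most $2^{k_0}$. Since $w_{k+k_0}=2^{k_0}w_k$, it has range one at scale $k+k_0$, and its error there is at most $4^{k_0}C\delta$. In the original units, $\beta_{k+k_0}\le C\delta b$.
\end{proof}

\subsection{Step 6. The contradiction.}

Apply Proposition~\ref{prop:improve} with $\delta=2^{-1000k_0-2}$. This fixes the absolute constants $m$ and $L$, independently of $B$. We compare $(\beta_k)$ with a sequence $(\Psi_k)$, defined using a counter. Start with $\Psi_{20a}=1$ and the counter at $\lceil Ba/40000\rceil$. For $i=20a+1,\dots,Ba$, take a step of one of three kinds.
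\begin{enumerate}
\item \emph{Up:} if $i$ is within $2m$ of $20a$ or of a scale which is not good, put $\Psi_i=2\Psi_{i-1}$ and add one to the counter.
\item \emph{Steep:} otherwise, if the counter is positive, put $\Psi_i=2^{-1000}\Psi_{i-1}$ and subtract one from it.
\item \emph{Gentle:} in the remaining case, put $\Psi_i=2^{-1/100}\Psi_{i-1}$.
\end{enumerate}
By Lemma~\ref{lem:good} there are at most $Ca$ up steps. Fix $B\ge10^4$ so large that at most $Ba/39000$ steps are not gentle. Then $\Psi_i\ge2^{-i/100-Ba/39}$, and Lemma~\ref{lem:apriori} gives $\beta_i\le\Psi_i$ for $i\ge Ba/2$ and for $i=20a$.

We claim that $\beta_i\le\Psi_i$ at all scales. If not, let $\Theta>1$ be the maximum of $\beta_i/\Psi_i$, and let $i<Ba/2$ be the first scale attaining it. Step $i$ is not up, because $\beta_i\le2\beta_{i-1}$. So $k=i-k_0$ is a good scale. Put $b=2\Theta\Psi_k$.

If there is no up step in $(k,k+m]$, then hypothesis (i) of Proposition~\ref{prop:improve} holds. If there is one, it belongs to a string of at least $2m$ up steps. Let $j$ be the first later scale at which the counter is zero; then $k+m\le j\le Ba$. In $(k,j]$, at most $m$ steps are gentle, and the number of steep steps is at least $m$ and at least the number of up steps. So at least a third of these steps are steep. Hence $\Psi_j\le2^{-4(j-k)}\Psi_k$, and hypothesis (ii) holds. In both cases,
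\[
\beta_i\le\delta b\le2\delta\,2^{1000k_0}\Theta\Psi_i<\Theta\Psi_i ,
\]
contrary to the choice of $i$. The claim follows.

Finally, let $k^*$ be the first scale at which the counter is zero. Then $k^*\le20a+Ba/39000$ and $\Psi_{k^*}\le2^{-Ba/40}$. Therefore
\[
\beta_{k^*}\le2^{-Ba/40}<2^{-5k^*},
\]
which contradicts Lemma~\ref{lem:apriori}. So Assumption~\ref{ass} is false, and Theorem~\ref{thm:convex} holds with $q=3B$.\qed

\end{document}
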